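\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{open*}{Open questions}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{A Wronskian Approach to Identity Testing\\ for Bounded-Read Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An arithmetic formula is read-$k$ if each variable labels at most $k$ of
its leaves. For constant $k$, efficient deterministic identity tests were
known for such formulas under one of three additional assumptions:
multilinearity, constant depth, or $k\le 4$.

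We remove these assumptions. For every fixed $k$ and over every field, we
obtain a whitebox test running in polynomial time and an explicit hitting
set of size $n^{O(\log n)}$, where $n$ is the number of variables. The
proof shows that a Wronskian determinant inherits certain zeros of the
formula, and that one occurrence of each of many variables can be factored
out of this determinant.

A second Wronskian argument applies when $k$ grows with $n$. It gives
hitting sets of size $n^{O(\sqrt{kn})}$, and hitting sets of subexponential
size for arbitrary formulas with $n^{2-\varepsilon}$ leaves.
\end{abstract}

\section{Introduction}

Polynomial identity testing (PIT) asks whether a given arithmetic
expression computes the zero polynomial. Evaluation at a random point gives
the answer with high probability. Finding an efficient deterministic test
is a central problem of algebraic complexity, closely tied to lower
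bounds~\cite{KI04}. It is open even for \emph{formulas}, that is, for trees
of additions and multiplications.

A natural way to restrict a formula is to bound the number of times it
reads its input. A formula is \emph{read-$k$} if no variable labels more
than $k$ leaves. Shpilka and Volkovich~\cite{SV15} gave identity tests for
sums of a constant number of read-once formulas, and Minahan and
Volkovich~\cite{MV18} found hitting sets of polynomial size for this class.
Anderson, van Melkebeek and Volkovich~\cite{AMV15} treated
\emph{multilinear} read-$k$ formulas, in polynomial time when the formula is
given and in quasi-polynomial time when it is accessed as a black box.
Agrawal, Saha, Saptharishi and Saxena~\cite{ASSS16} treated read-$k$
formulas of \emph{constant depth}, in zero or large characteristic.

Without multilinearity or a bound on the depth, progress has been limited
to small values of $k$. Read-2 and read-3 formulas were handled by Mahajan,
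Rao and Sreenivasaiah~\cite{MRS14} in the whitebox model and by
Prakriya~\cite{Pra19} in the blackbox model. Read-4 formulas were handled
recently by Kaplan and Shpilka~\cite{KS26}, in characteristic $0$ or at
least $5$. To our knowledge, no subexponential test was known for general
read-5 formulas.

In this article we solve the problem for every constant $k$, over every
field. For read-$k$ formulas in $n$ variables we give a whitebox test whose
cost is polynomial in the size of the formula and in
$$n^{2^{O(k^3)}},$$
and an explicit hitting set of size
$$n^{2^{O(k^3)}\log n}$$
(Theorems~\ref{thm_white} and~\ref{thm_black}). The hitting set still works
after an invertible affine change of variables. For growing $k$ we give a
different hitting set, of size $n^{O(\sqrt{kn})}$ (Theorem~\ref{thm_large}).
It yields hitting sets of size $2^{O(n^{1-\varepsilon/3}\log n)}$ for all
formulas with at most $n^{2-\varepsilon}$ leaves
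(Corollary~\ref{cor_size}). Two limitations should be noted. For constant
$k$ and unbounded depth our hitting set is quasi-polynomial, not
polynomial. Also, our dependence on $k$ is worse than the $k^{O(k)}$
obtained in~\cite{AMV15} for multilinear formulas.

Our method comes from the work of Koiran, Portier and Tavenas on the real
$\tau$-conjecture~\cite{KPT15}. To count the real zeros of a sum of
products of powers, they pass to the Wronskian of the summands. This
determinant controls the zeros of the sum, and it is easier to analyze
because the long products can be pulled out of it. Derivatives and
Wronskians have since been used for several other classes of circuits (see
for instance~\cite{DDS21,BLMSSS26}).

We apply this idea to zeros of another kind: we count the coordinate
hyperplanes $x_j=0$ on which a polynomial vanishes. Suppose that $g$ is
computed deep inside a formula. Then the output has the form $Ag+B$, where
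$A$ is a long product of subformulas and $B$ may be complicated. If we
differentiate only with respect to variables that occur in neither $A$ nor
$B$, then for any further polynomial $h$ the Wronskians satisfy
\begin{equation}\label{eq_idea}
W(1,\,Ag+B,\,h)=A\cdot W(1,\,g,\,h).
\end{equation}
After a suitable translation, $A$ vanishes on no coordinate hyperplane and
can be discarded. All the leaves that contribute to $A$ and $B$ have then
disappeared, so many variables have lost one occurrence. After $k$ rounds
they have none left.

Several other ingredients are known. The general plan is due to Shpilka and
Volkovich~\cite{SV15} and was also followed in~\cite{AMV15,KS26}: translate
the formula so that its subformulas do not vanish at the origin, and prove
that some monomial with few variables appears. The generator of
Section~\ref{sec_pit} and the induction on size also come
from~\cite{SV15,AMV15}. The closest use of determinants is
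in~\cite{ASSS16}, where common factors are extracted from Jacobians of
bounded-read formulas. There, each round removes one layer of the formula,
which is why the depth has to be constant. The new point here is that a
round removes one \emph{read}.

Section~\ref{sec_wronskian} contains the result on Wronskians
(Theorem~\ref{thm_wronskian}). In Section~\ref{sec_formulas} we apply it to
formulas and obtain a monomial with few variables
(Theorem~\ref{thm_support}). The two identity tests are given in
Section~\ref{sec_pit}. Section~\ref{sec_large} deals with large $k$, and
Section~\ref{sec_limits} shows how far Theorem~\ref{thm_support} could be
improved.

\section{Coordinate hyperplanes as zeros of a Wronskian}\label{sec_wronskian}

Throughout the paper $\F$ is an arbitrary field. Polynomials belong to
$\F[x]=\F[x_1,\ldots,x_n]$ unless stated otherwise. If $X$ is a set of
variables, $X^c$ denotes the set of the other variables.

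To cover all characteristics we use Hasse derivatives. If $p$ is a
polynomial in variables $Y$, then $\partial^\beta p$ is the coefficient of
$U^\beta$ in $p(Y+U)$. A \emph{Wronskian} of $p_1,\ldots,p_N$ with respect
to $Y$ is a determinant
$$\det\left(\left(\partial^{\beta_i}p_j\right)_{1\le i,j\le N}\right),$$
where $\beta_1,\ldots,\beta_N$ are arbitrary multi-indices.

\begin{lemma}\label{lem_criterion}
Let $E$ be a field. Polynomials $p_1,\ldots,p_N\in E[Y]$ are linearly
independent over $E$ if and only if one of their Wronskians with respect to
$Y$ is nonzero.
\end{lemma}

\begin{proof}
A linear relation between the $p_j$ also holds between their derivatives.
Conversely, the value of $\partial^\beta p_j$ at $Y=0$ is the coefficient
of $Y^\beta$ in $p_j$. If the $p_j$ are independent, their matrix of
coefficients has a nonzero minor of size $N$, and this minor is the value
of a Wronskian at $Y=0$.
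\end{proof}

\begin{definition}
For a finite list of polynomials $\sigma$ and a set of variables $X$, we
denote by $\rk_X(\sigma)$ the transcendence degree of $\F(X^c)(\sigma)$
over $\F(X^c)$.
\end{definition}

We will use three standard facts. First, the transcendence degree of a list
does not increase when the base field is enlarged; in particular
$\rk_Y(\sigma)\le\rk_X(\sigma)$ for $Y\subseteq X$. Second, an
algebraically independent family can be completed to a transcendence basis
by elements of any generating set. Third, let $R$ be a finitely generated
domain over a field. The quotient of $R$ by a nonzero prime ideal has
smaller transcendence degree than $R$ \cite[Theorem~I.1.8A]{Har77}.

The next theorem transfers zeros from a polynomial in $\sigma$ to a
Wronskian built from a simpler list $\tau$.

\begin{theorem}\label{thm_wronskian}
Let $Y$ and $Z$ be disjoint nonempty subsets of a set of variables $X$. Let
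$\cO$ be the ring of fractions $p/q$ with $p,q\in\F[Y^c]$ and $q(0)\ne0$.
Let $\sigma$ and $\tau$ be finite lists of polynomials such that:
\begin{enumerate}
\item[(i)] the algebra $\F[X^c][\sigma]$ contains a nonzero polynomial
  divisible by every variable of $Z$;
\item[(ii)] $\rk_Y(\sigma)=\rk_X(\sigma)$;
\item[(iii)] $\cO[\sigma]=\cO[\tau]$.
\end{enumerate}
Then there are a set $Y_0\subseteq Y$ of $\rk_X(\sigma)$ variables and a
Wronskian $W$ with respect to $Y_0$, formed from monomials in the entries
of $\tau$, such that $W$ is nonzero and is divisible by every variable of
$Z$.
\end{theorem}

\begin{proof}
Let $\rho=\rk_X(\sigma)$. By (ii) and (iii) we have $\rk_Y(\tau)=\rho$.
Choose entries $\tau_1,\ldots,\tau_\rho$ of $\tau$ that are algebraically
independent over $\F(Y^c)$. Complete them to a transcendence basis of
$\F(x)$ over $\F(Y^c)$ by variables of $Y$, and let $Y_0$ be the set of the
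$\rho$ unused variables of $Y$. Then $\tau_1,\ldots,\tau_\rho$ are
algebraically independent over $E=\F(Y_0^c)$.

Fix $z\in Z$ and denote the substitution $z=0$ by a bar. It maps
$\F(X^c)[\sigma]$ onto the domain $\F(X^c)[\bar\sigma]$, and by (i) its
kernel is nonzero. Hence $\bar\sigma$ has transcendence degree less than
$\rho$ over $\F(X^c)$. The same is true over the larger field
$E_z=\F((Y_0\cup\{z\})^c)$.

The substitution is also defined on $\cO[Y]$, because the denominators do
not vanish at the origin, and it sends $\cO$ into $E_z$. By (iii), the
polynomials $\bar\tau_1,\ldots,\bar\tau_\rho$ therefore lie in
$E_z[\bar\sigma]$. So they satisfy a nontrivial algebraic relation over
$E_z$. Choose such a relation for each $z\in Z$, and let $D$ bound their
degrees.

Let $p_1,\ldots,p_N$ be all the monomials of degree at most $D$ in
$\tau_1,\ldots,\tau_\rho$. They are linearly independent over $E$. By
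Lemma~\ref{lem_criterion} they have a nonzero Wronskian $W\in\F[x]$ with
respect to $Y_0$. For $z\in Z$, the substitution $z=0$ commutes with
differentiation in $Y_0$, and $\bar p_1,\ldots,\bar p_N$ are linearly
dependent over $E_z$. Hence $\overline W=0$, that is, $z$ divides $W$.
\end{proof}

Hypothesis (iii) is the general form of the factorization~\eqref{eq_idea}.
Suppose for instance that $\sigma=(Ag+B,g_2,\ldots,g_\rho)$ and
$\tau=(g,g_2,\ldots,g_\rho)$, where $A,B\in\F[Y^c]$ and $A(0)\ne0$. The
monomials of degree at most $D$ in the two lists are related by a
triangular matrix over $\F[Y^c]$ with powers of $A$ on the diagonal. Their
Wronskians thus differ by a power of $A$, which is divisible by no
variable.

\section{Application to formulas}\label{sec_formulas}

In this section we prove that a suitably translated read-$k$ formula
computes either zero or a polynomial having a monomial with $2^{O(k^3)}$
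variables. A Wronskian of subformulas is no longer a bounded-read formula,
so the induction must be carried out on a larger class. We will use
arbitrary polynomials in the values of a few disjoint pieces of the
formula.

\subsection{Pieces of a formula}

A formula is a rooted tree whose internal nodes have two children and are
labelled by $+$ or $\times$. Its leaves are labelled by variables or
constants. In this section a leaf may more generally carry any polynomial
in a single variable $x_j$, and we then call it an $x_j$-leaf. The formula
is read-$k$ if it has at most $k$ $x_j$-leaves for each $j$. This property
is preserved by translations. An $X$-leaf is an $x_j$-leaf with $x_j\in X$.
We write $T_v$ for the set of nodes of the subtree rooted at $v$, and $[v]$
for the polynomial computed at $v$.

A \emph{piece} $P$ has one of the two following forms, and comes with a
list $\sigma(P)$ of one or two polynomials, called its \emph{data}.
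\begin{itemize}
\item A subtree $T_v$. Its data is $[v]$.
\item A \emph{context} $(v,w)$, where $w\in T_v$. Its set of nodes is
  $T_v\setminus T_w$, which is empty if $v=w$. It consists of the path from
  $v$ to $w$, without $w$, and of the subtrees hanging from this path,
  which we call its \emph{legs}. If $T_w$ is replaced by a new variable
  $\xi$, then $v$ computes a polynomial $A\xi+B$. The data of the context
  is $(A,B)$. Here $A$ is the product of the values of the legs attached to
  $\times$ nodes.
\end{itemize}
In both cases the data depend only on the labels of the leaves of $P$.

\begin{definition}\label{def_regular}
A \emph{factor} of a piece $P$ is a node $u$ such that $T_u\subseteq P$ and
the parent of $u$ is a $\times$ node of $P$. The piece is \emph{regular} if
$[u](0)\ne0$ for each of its factors $u$.
\end{definition}

A piece contained in a regular piece is regular, and the data $(A,B)$ of a
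regular context satisfy $A(0)\neq0$.

The following decomposition is classical; it underlies Kalorkoti's lower
bound for formulas~\cite{Kal85}.

\begin{lemma}\label{lem_cut}
Let $P$ be a piece. Let $U$ be a set of $\ell$ nodes whose subtrees are
pairwise disjoint and contained in $P$. There are at most $2\ell+1$
pairwise disjoint pieces, contained in $P$ and disjoint from the subtrees
$T_u$ ($u\in U$), with the following properties. They contain all the
leaves of $P$ outside these subtrees. Their data, together with the
polynomials $[u]$ ($u\in U$), generate an $\F$-algebra that contains
$\sigma(P)$.
\end{lemma}

\begin{proof}
If $\ell=0$ we take $P$ itself. Otherwise, let $v$ be the top node of $P$.
Call \emph{terminals} the nodes of $U$, and also $w$ if $P$ is a context
$(v,w)$. The paths from $v$ to the terminals form a tree with at most
$\ell+1$ leaves. So this tree has at most $\ell$ \emph{forks}, that is,
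nodes with both children in the tree.

To each fork or terminal $u'$ we associate the context $(u'',u')$, where
$u''=v$ if there is no fork strictly above $u'$, and otherwise $u''$ is the
child in the direction of $u'$ of the nearest such fork. These contexts,
the forks and the subtrees of the terminals partition $T_v$. We can now
evaluate $v$ from the bottom up, with $\xi$ in place of $T_w$ if $P$ is a
context. We use only the values $[u]$, the affine maps of these contexts,
and the operations at the forks. The result is a polynomial in $\xi$ with
coefficients in the required algebra.
\end{proof}

We next choose a smaller piece in which to differentiate. The choice is a
variant of the usual separator argument for formulas~\cite{Bre74}.

\begin{lemma}\label{lem_half}
Let $P$ be a regular piece in which $N\ge2$ leaves are marked. There is a
piece $Q\subseteq P$ with at least $N/4$ and at most $N/2$ marked leaves,
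such that:
\begin{enumerate}
\item[(a)] the leaves of $P\setminus Q$ lie in at most three pairwise
  disjoint pieces contained in $P\setminus Q$, whose data generate,
  together with $\sigma(Q)$, an $\F$-algebra containing $\sigma(P)$;
\item[(b)] if $Y$ is a set of variables with no leaf in $P\setminus Q$, and
  $\cO$ is as in Theorem~\ref{thm_wronskian}, then
  $\cO[\sigma(P)]=\cO[\sigma(Q)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any subtree with at least $N/4$ marked leaves contains a subtree with
between $N/4$ and $N/2$ of them: as long as there are more than $N/2$, move
to the child that has more. We distinguish three cases. In each of them the
auxiliary contexts are regular and contained in $P\setminus Q$. Their data
$A_i,B_i$ therefore belong to $\cO$, and each $A_i$ is invertible in $\cO$.
\begin{itemize}
\item First case: $P=T_v$. We take a subtree $Q=T_u$ as above. If
  $(A_1,B_1)$ is the data of $(v,u)$, then $[v]=A_1[u]+B_1$. This proves
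  (a) and (b).

\item Second case: $P=(v,w)$ and every leg has fewer than $N/4$ marked
  leaves. We take $Q=(v,w')$, where $w'$ is the highest node on the path to
  $w$ for which $Q$ has at least $N/4$ marked leaves. Then $Q$ has fewer
  than $N/2$ of them. If $(A_1,B_1)$ is the data of $(w',w)$, then
  $$A_P=A_QA_1,\qquad B_P=A_QB_1+B_Q.$$
  This proves (a) and (b).

\item Third case: $P=(v,w)$ has a leg $T_l$ with at least $N/4$ marked
  leaves. We take a subtree $Q=T_u\subseteq T_l$ as above. Let $g$ be the
  parent of $l$ and $g'$ its other child. Let $(A_1,B_1)$, $(A_2,B_2)$ and
  $(A_3,B_3)$ be the data of $(v,g)$, $(g',w)$ and $(l,u)$. Then
  $[l]=A_3[u]+B_3$, and
  $$
  (A_P,B_P)=
  \begin{cases}
    \bigl(A_1A_2,\ A_1([l]+B_2)+B_1\bigr)&\text{if $g$ is a $+$ node,}\\
    \bigl(A_1A_2[l],\ A_1B_2[l]+B_1\bigr)&\text{if $g$ is a $\times$ node.}
  \end{cases}
  $$
  This proves (a), and shows that $A_P,B_P\in\cO[\sigma(Q)]$. Conversely,
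  $[u]$ is recovered over $\cO$ from $B_P$ in the first line and from $A_P$
  in the second.\qedhere
\end{itemize}
\end{proof}

\subsection{Removing one read}

A \emph{system} $\cS$ is a family of pairwise disjoint regular pieces of a
formula. We denote by $\sigma(\cS)$ the list of all their data.

\begin{definition}
Let $\cS$ be a system and $X$ a set of variables. The pair $(\cS,X)$ is
\emph{critical} if $\F[X^c][\sigma(\cS)]$ contains a nonzero polynomial
divisible by every variable of $X$.

The pair is \emph{$\kappa$-uniform} if every piece contains an $X$-leaf,
all the variables of $X$ have the same number of leaves in any given piece,
and each of them has at most $\kappa$ leaves in all the pieces together.
Its \emph{rank} is $\rk_X(\sigma(\cS))$.
\end{definition}

A critical pair remains critical if we replace $X$ by a subset, if we
delete a piece without $X$-leaves, or if we replace a piece by smaller
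disjoint pieces whose data generate its own. A $\kappa$-uniform pair has at
most $\kappa$ pieces, so its rank is at most $2\kappa$. A critical pair
with $X\ne\emptyset$ has at least one piece and has rank at least $1$,
since a nonzero polynomial divisible by a variable of $X$ is transcendental
over $\F(X^c)$.

\begin{lemma}\label{lem_uniform}
Let $(\cS,X)$ be a critical pair with at most $r$ pieces. Assume that each
variable of $X$ has at most $\kappa$ leaves in these pieces. Then there is
a $\kappa$-uniform critical pair $(\cS',X')$ with
$|X'|\ge|X|/(r+1)^\kappa$.
\end{lemma}

\begin{proof}
Classify the variables of $X$ by their number of leaves in each piece.
There are at most $(r+1)^\kappa$ classes. Let $X'$ be a largest one, and
delete the pieces without $X'$-leaves.
\end{proof}

The next proposition is the main step. Either the pair can be simplified in
an elementary way, or the Wronskian removes one read.

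\begin{proposition}\label{prop_step}
Let $(\cS,X)$ be a $\kappa$-uniform critical pair with $|X|\ge2$. There is
a critical pair $(\cS',X')$ of one of the following kinds:
\begin{enumerate}
\item it is $\kappa$-uniform with $\cS'=\cS$, its rank is smaller, and
  $|X'|\ge|X|/8$;
\item it is $\kappa$-uniform, it has more pieces, and
  $|X'|\ge|X|/(8(\kappa+1)^3)$;
\item it is $(\kappa-1)$-uniform, and
  $|X'|\ge|X|/(2(5\kappa^2+1)^\kappa)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a piece $P\in\cS$. Each variable of $X$ has the same number
$\mu\ge1$ of leaves in $P$. Mark these $\mu|X|$ leaves and let $Q$ be given
by Lemma~\ref{lem_half}. Let $Y$ be the set of variables of $X$ whose $\mu$
leaves in $P$ all lie in $Q$, and let $Z=X\setminus Y$. Since $Q$ contains
at most half of the marked leaves, $|Z|\ge|X|/2$. Since it contains at
least a quarter of them, at least $|X|/4$ variables of $X$ have a leaf in
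$Q$.

Suppose first that $|Y|<|X|/8$. Then at least $|X|/8$ variables of $X$ have
leaves both in $Q$ and in $P\setminus Q$. Replace $P$ by $Q$ and the at
most three pieces of Lemma~\ref{lem_half}(a). Classify these variables by
their numbers of leaves in those three pieces, let $X'$ be a largest of the
at most $(\kappa+1)^3$ classes, and delete the pieces without $X'$-leaves.
The other pieces of $\cS$ all remain, and $P$ has been replaced by at least
two pieces. We obtain a pair of the second kind.

Suppose now that $|Y|\ge|X|/8$, and let $\sigma=\sigma(\cS)$. If
$\rk_Y(\sigma)<\rk_X(\sigma)$, then $(\cS,Y)$ is of the first kind.

There remains the case $\rk_Y(\sigma)=\rk_X(\sigma)$. Let $\cS_1$ be
obtained from $\cS$ by replacing $P$ by $Q$ alone, and let
$\tau=\sigma(\cS_1)$. No variable of $Y$ has a leaf in $P\setminus Q$, so
$\cO[\sigma]=\cO[\tau]$ by Lemma~\ref{lem_half}(b).
Theorem~\ref{thm_wronskian} gives a set $Y_0\subseteq Y$ of at most
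$2\kappa$ variables and a nonzero Wronskian $W$, with respect to $Y_0$, of
monomials in $\tau$. It is divisible by every variable of $Z$.

We express $W$ in terms of a new system. The pieces of $\cS_1$ contain at
most $2\kappa^2$ $Y_0$-leaves. Apply Lemma~\ref{lem_cut} to each piece,
taking for $U$ its $Y_0$-leaves. This gives a system $\cS_2$ with at most
$4\kappa^2+\kappa\le5\kappa^2$ pieces and without $Y_0$-leaves, such that
the entries of $\tau$ lie in
$$R=\F[Y_0][\sigma(\cS_2)].$$
The polynomials of $\sigma(\cS_2)$ do not involve $Y_0$, so $R$ is closed
under differentiation in $Y_0$. Hence $W\in R$. As $Y_0\subseteq Z^c$, the
pair $(\cS_2,Z)$ is critical.

Finally, every variable of $Z$ has a leaf in $P\setminus Q$, and this leaf
belongs to no piece of $\cS_2$. So it has at most $\kappa-1$ leaves in
$\cS_2$. Lemma~\ref{lem_uniform} gives a pair of the third kind.
\end{proof}

\begin{corollary}\label{cor_critical}
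Every $\kappa$-uniform critical pair $(\cS,X)$ satisfies
$|X|\le2^{16\kappa^3}$.
\end{corollary}

\begin{proof}
We use induction on $\kappa$. For $\kappa=0$ there is no piece, so $X$ is
empty. For $\kappa\ge1$, apply Proposition~\ref{prop_step} repeatedly,
until only one variable remains or the third case occurs. The number of
pieces stays between $1$ and $\kappa$, so the second case occurs at most
$\kappa-1$ times. The rank stays between $1$ and $2\kappa$, so the first
case occurs at most $2\kappa-1$ times in a row, and at most $2\kappa^2$
times in all. By the induction hypothesis,
$$
|X|\le 8^{2\kappa^2}\cdot\bigl(8(\kappa+1)^3\bigr)^{\kappa}\cdot
2(5\kappa^2+1)^{\kappa}\cdot2^{16(\kappa-1)^3}.
$$
Since $\kappa+1\le2^\kappa$ and $5\kappa^2+1\le8^\kappa$, the right-hand
side is at most $2^{16\kappa^2+16(\kappa-1)^3}\le2^{16\kappa^3}$.
\end{proof}

From now on we set
$$c=c(k)=2^{18k^3}.$$

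\begin{theorem}\label{thm_support}
Let $\cS$ be a system of at most three pieces in a read-$k$ formula. Every
nonzero polynomial $f\in\F[\sigma(\cS)]$ has a monomial that involves at
most $c$ variables.

In particular, this holds for the polynomial computed by the formula, if it
is nonzero and no input of a $\times$ node vanishes at the origin.
\end{theorem}

\begin{proof}
Choose a monomial of $f$ whose set of variables $X$ is minimal for
inclusion. Set the variables of $X^c$ to zero in the formula. The pieces
remain regular, and $f$ becomes a nonzero polynomial in their new data. By
minimality, each of its monomials contains all the variables of $X$. So
$(\cS,X)$ is critical for the new formula. Lemma~\ref{lem_uniform} and
Corollary~\ref{cor_critical} give $|X|\le4^k\,2^{16k^3}\le c$. For the last
statement, take the whole formula as the only piece.
\end{proof}

\section{Algorithms for identity testing}\label{sec_pit}

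A whitebox algorithm receives the formula itself. A blackbox algorithm may
only evaluate it, and amounts to a \emph{hitting set}: a set of points on
which no nonzero polynomial of the class vanishes identically. As usual, a
field with too few elements is replaced by an extension. In this section
and the next, the leaves of the input formula carry variables or constants,
and $n\ge2$. A read-$k$ formula then has degree at most $k$ in each
variable.

\subsection{A blackbox algorithm}

We use the generator of Shpilka and Volkovich~\cite{SV15}. Fix distinct
$\alpha_1,\ldots,\alpha_n\in\F$. Let $\lambda_j$ be the polynomial of
degree $n-1$ that equals $1$ at $\alpha_j$ and $0$ at the other $\alpha_i$.
Define
$$
G_t(y_1,\ldots,y_t,\theta_1,\ldots,\theta_t)
=\Bigl(\sum_{i=1}^t y_i\lambda_j(\theta_i)\Bigr)_{1\le j\le n}.
$$
Images are taken over the algebraic closure $\overline\F$. The image of
$G_t$ contains every vector with at most $t$ nonzero coordinates. The image
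of $G_{t+t'}$ is the sum of the images of $G_t$ and $G_{t'}$. We say that
$G_t$ \emph{hits} $f$ if $f\circ G_t\ne0$.

It costs nothing to allow an affine change of variables, as was done for
read-once formulas in~\cite{MS21} and for read-4 formulas in~\cite{KS26}.
So let $\ell:\F^n\to\F^m$ be a surjective affine map; the reader may think
of the identity. If a formula in $m$ variables computes $F\neq 0$, then
$F\circ\ell\ne0$.

\begin{lemma}\label{lem_gen}
Consider at most three pairwise disjoint pieces of a read-$k$ formula in
$m$ variables, and a nonzero polynomial $F$ that is computed by the formula
and lies in the algebra generated by their data. If $G_t$ hits
$[u]\circ\ell$ for every factor $u$ of these pieces, then $G_{t+kc}$ hits
$F\circ\ell$.
\end{lemma}

\begin{proof}
The map $G_t$ hits the product of the polynomials $[u]\circ\ell$. So none
of them vanishes at some point $a$ of its image. After translation of the
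formula by $\ell(a)$, the pieces are regular. By Theorem~\ref{thm_support}
over $\overline\F$, the polynomial $F(\ell(a)+x)$ has a monomial with at
most $c$ variables. This monomial has degree at most $kc$.

As $\ell$ is surjective, $(F\circ\ell)(a+x)$ also has a nonzero homogeneous
component of degree at most $kc$. It therefore has a monomial with at most
$kc$ variables, and it is nonzero at some vector $b$ with at most $kc$
nonzero coordinates. The point $a+b$ lies in the image of $G_{t+kc}$.
\end{proof}

The \emph{product depth} of a formula is the largest number of maximal runs
of consecutive $\times$ nodes on a path from the root to a leaf.

\begin{theorem}\label{thm_black}
Let $f=F\circ\ell$, where $F\ne0$ is computed by a read-$k$ formula and
$\ell:\F^n\to\F^m$ is a surjective affine map. Then $G_t$ hits $f$ for
$$t=kc\,\bigl(\lceil\log_2(kn)\rceil+1\bigr).$$
If the formula has product depth at most $\Delta$, one may also take
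$t=kc(\Delta+1)$.

In both cases the polynomials in question have an explicit hitting set of
size $(kn^2+1)^{2t}$. For fixed $k$, this size is $n^{O(\log n)}$ in
general and $n^{O(\Delta+1)}$ for product depth $\Delta$.
\end{theorem}

\begin{proof}
A $\times$ node with an identically zero input can be replaced by a leaf
labelled $0$. So we may assume that all the inputs of $\times$ nodes
compute nonzero polynomials.

We show by induction on $j$ that $G_{kc(j+1)}$ hits $f$ whenever the
formula has at most $2^j$ leaves labelled by variables. For $j=0$ the
polynomial $f$ is affine, and $G_1$ hits it. Let $j\ge1$, and assume that
there are more than $2^{j-1}$ such leaves. Let $w$ be a lowest node whose
subtree has more than $2^{j-1}$ of them. It is an internal node; let
$w_1,w_2$ be its children and let $v$ be the root. The data of the three
pieces $(v,w)$, $T_{w_1}$ and $T_{w_2}$ generate an algebra containing $F$.
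Every subtree contained in one of these pieces has at most $2^{j-1}$
variable leaves. By the induction hypothesis, $G_{kcj}$ hits $[u]\circ\ell$
for all their factors $u$, and Lemma~\ref{lem_gen} completes the induction.
Since $m\le n$, there are at most $kn$ variable leaves, which gives the
first claim.

For the second claim we use induction on $\Delta$. If $\Delta=0$, then $f$
is affine. Otherwise, every input of a $\times$ node is a product of
nonzero subformulas of product depth at most $\Delta-1$. After composition
with $\ell$, it is hit by $G_{kc\Delta}$. We apply Lemma~\ref{lem_gen} with
the whole formula as the only piece.

Finally, $f\circ G_t$ has $2t$ variables and degree at most $kn^2$ in each.
So it does not vanish on a whole grid with $kn^2+1$ values per coordinate.
The image of this grid under $G_t$ is the required hitting set.
\end{proof}

\subsection{A whitebox algorithm}

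When the formula is given, the translation can be computed one node at a
time. This removes the logarithm from the exponent.

\begin{theorem}\label{thm_white}
Let $\F$ have more than $s^2$ elements. There is a deterministic algorithm
which decides whether a read-$k$ formula with $s$ nodes and $n$ variables
computes the zero polynomial, using $O\bigl(s^2(kn+1)^{c}+s^4\bigr)$ field
operations. For fixed $k$, the problem is solvable in polynomial time over
$\mathbb Q$ and over finite fields.
\end{theorem}

\begin{proof}
We may assume that $k,n\le s$. Fix a set $\Lambda\subseteq\F$ of $k+1$
elements containing $0$. Let $H$ be the set of vectors of $\Lambda^n$ with
at most $c$ nonzero coordinates, so that $|H|\le(kn+1)^c$.

We process the nodes, children before parents, and modify the formula
without changing the polynomial that it computes. We also maintain a point
$a$, initially $0$, with the following properties. Every processed node
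that is still present is either a leaf labelled $0$ or is nonzero at $a$.
No processed $\times$ node has a child labelled $0$.

Let $v$ be the next node. If it is a $\times$ node with a child labelled
$0$, we replace $T_v$ by a leaf labelled $0$. Otherwise, no input of a
$\times$ node of $T_v$ vanishes at $a$. By Theorem~\ref{thm_support}, the
polynomial $[v](a+x)$ is zero or has a monomial with at most $c$ variables.
Its degree in each variable is at most $k$. Hence $[v]\ne0$ if and only if
$[v](a+b)\ne0$ for some $b\in H$.

We try all $b\in H$. If none works, we replace $T_v$ by a leaf labelled
$0$. If $b$ works, we consider the line $a+\gamma b$. On this line $[v]$ is
nonzero for $\gamma=1$, and the nonzero nodes processed earlier are nonzero
for $\gamma=0$. The product of all these polynomials in $\gamma$ is thus
nonzero, and it has degree at most $s^2$. Among $s^2+1$ values of $\gamma$
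we find one where it does not vanish, and we replace $a$ by $a+\gamma b$.

At the end, the formula computes zero if and only if it is a leaf labelled
$0$. Each node requires at most $|H|+s^2+1$ evaluations, of cost $O(s)$
each.

Over $\mathbb Q$ we take $\Lambda=\{0,\ldots,k\}$ and
$\gamma\in\{0,\ldots,s^2\}$. The coordinates of $a$ are then integers
bounded by $ks^3$, and all the values computed have polynomial bit size.
Over a finite field with at most $s^2$ elements, a large enough extension
of polynomial size can be found by exhaustive search.
\end{proof}

\section{A bound for large $k$}\label{sec_large}

Theorem~\ref{thm_black} gives nothing when $k$ exceeds $(\log n)^{1/3}$. We
now give a weaker bound which remains useful up to $k=n^{1-\varepsilon}$.
By Lemma~\ref{lem_cut}, a small block of variables interacts with the rest
of the formula through few polynomials. One can therefore generate all the
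blocks from a common source. This is an algebraic version of the way
randomness is reused by Nisan and Zuckerman~\cite{NZ96} and, for Boolean
formulas, by Impagliazzo, Meka and Zuckerman~\cite{IMZ19}.

The role of the extractor is played by the folded Wronskian. The following
lemma is known~\cite{GR08,GK16}, and we include its short proof.

\begin{lemma}\label{lem_folded}
Let $E$ be a field, and let $\omega\in E^*$ have multiplicative order at
least $D$. If $p_0,\ldots,p_{b-1}\in E[T]$ are linearly independent and
have degree less than $D$, then
$\det\bigl((p_i(\omega^jT))_{0\le i,j<b}\bigr)\ne0$.
\end{lemma}

\begin{proof}
After a change of basis, the $p_i$ are monic with distinct degrees $e_i$.
The coefficient of $T^{\sum e_i}$ in the determinant is then the
Vandermonde determinant of the distinct elements $\omega^{e_i}$.
\end{proof}

Let $1\le k\le n$, and set
$$b=\bigl\lceil\sqrt{n/k}\,\bigr\rceil,\qquad L=\lceil n/b\rceil,\qquad
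r=4kb+2,\qquad D=r+b.$$
Then $D+L=O(\sqrt{kn})$. Adding unused variables if necessary, we divide
the variables into $L$ blocks $X_1,\ldots,X_L$ of size $b$. Fix
$\omega\in\F^*$ of order at least $D$. For $y=(y_0,\ldots,y_{D-1})$ let
$p_y(T)=\sum_ey_eT^e$. We define a polynomial map
$\Gamma(y,\theta_1,\ldots,\theta_L)$ by substituting
$$X_i\longmapsto\bigl(p_y(\theta_i),\,p_y(\omega\theta_i),\ldots,
p_y(\omega^{b-1}\theta_i)\bigr).$$

\begin{theorem}\label{thm_large}
If $f\ne0$ is computed by a read-$k$ formula over any extension of $\F$,
then $f\circ\Gamma\ne0$. Consequently, read-$k$ formulas in $n$ variables
have an explicit hitting set of size $n^{O(\sqrt{kn})}$.
\end{theorem}

\begin{proof}
Let $f_i$ be obtained from $f$ by making the substitution in the first $i$
blocks. We assume that $f_{i-1}\ne0$ and show that $f_i\ne0$.

There are at most $kb$ $X_i$-leaves. Applying Lemma~\ref{lem_cut} to them,
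we get at most $2kb+1$ pieces, and hence at most $r$ data, which do not
involve $X_i$. So
$$f_{i-1}=C(X_i,g_1,\ldots,g_r)$$
for some polynomial $C$, where the $g_j$ involve only $y$,
$\theta_1,\ldots,\theta_{i-1}$ and the later blocks. Adjoin all these
variables except $y$ to the field of coefficients, and let $E$ be the
algebraic closure of the result. We view $g=(g_1,\ldots,g_r)$ as a
polynomial map $E^D\to E^r$.

Choose $y^0\in E^D$ such that $C_0=C(X_i,g(y^0))$ is a nonzero polynomial
in $X_i$. Let $V$ be an irreducible component of the nonempty set
$\{y\mid g(y)=g(y^0)\}$. It has dimension at least $D-r=b$. Take a smooth
point of $V$, and view the tangent space there as a space of polynomials of
degree less than $D$. By Lemma~\ref{lem_folded} there is $\theta\in E$ such
that the linear map
$$\pi(y)=\bigl(p_y(\omega^j\theta)\bigr)_{0\le j<b}$$
sends this tangent space onto $E^b$. Hence $\pi(V)$ is dense in $E^b$, and
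$C_0(\pi(y))\ne0$ for some $y\in V$. This is the value of $f_i$ at $y$ and
$\theta_i=\theta$. So $f_i\ne0$.

The polynomial $f_L=f\circ\Gamma$ has $D+L$ variables and degree at most
$knD$. The image under $\Gamma$ of a grid with $knD+1$ values per
coordinate is therefore a hitting set.
\end{proof}

A few variables may even be read arbitrarily often, so the result applies
to formulas without any restriction on the reads.

\begin{corollary}\label{cor_size}
For $n\le s\le n^2$, formulas in $n$ variables with at most $s$ leaves have
an explicit hitting set of size $n^{O((sn)^{1/3})}$.
\end{corollary}

\begin{proof}
Let $k=\lceil s^{2/3}n^{-1/3}\rceil\le n$ and $h=\lfloor s/k\rfloor$. Given
a formula computing $f\ne0$, let $X$ be the set of variables read more than
$k$ times. Then $|X|\le h$. Over the field $\F(X)$ the formula is read-$k$.
By Theorem~\ref{thm_large}, $f$ is nonzero at a point that agrees outside
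$X$ with a point of the image of $\Gamma$. Such a point lies in the image
of $\Gamma+G_h$, where the two maps use disjoint variables. The nonzero
polynomial $f\circ(\Gamma+G_h)$ has $O(\sqrt{kn}+h)=O((sn)^{1/3})$
variables and degree $n^{O(1)}$, and we conclude with a grid.
\end{proof}

\section{Limits of Theorem~\ref{thm_support}}\label{sec_limits}

The regularity assumption in Theorem~\ref{thm_support} is necessary, as the
read-once formula $x_1x_2\cdots x_n$ shows. Under this assumption, the
number of variables in the monomial must still grow at least linearly with
$k$. This follows from the classical interpolation formula for the
elementary symmetric polynomials.

\begin{proposition}
If $\F$ has more than $k$ elements, the monomial $x_1\cdots x_k$ is
computed by a read-$k$ formula, with affine leaves, in which no input of a
$\times$ node vanishes at the origin.
\end{proposition}

\begin{proof}
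Let $\gamma_0=0,\gamma_1,\ldots,\gamma_k$ be distinct elements of $\F$. The
polynomial $\prod_j(1+\gamma x_j)$ has degree $k$ in $\gamma$, with leading
coefficient $x_1\cdots x_k$. By Lagrange interpolation,
$$
x_1\cdots x_k=\sum_{i=0}^k\frac{1}{\prod_{l\ne i}(\gamma_i-\gamma_l)}
\prod_{j=1}^k(1+\gamma_ix_j).
$$
The term $i=0$ is constant, each other term reads each variable once, and
all the factors are nonzero at the origin.
\end{proof}

The best constant in Theorem~\ref{thm_support} thus lies between $k$ and
$2^{18k^3}$. A polynomial bound would give quasi-polynomial identity tests
for polylogarithmic $k$. The logarithm in Theorem~\ref{thm_black} has a
different origin: it is the cost of finding, without seeing the formula, a
point where its subformulas do not vanish. For $k=1$ this cost can be
avoided~\cite{MV18}.

\begin{open*}
Does Theorem~\ref{thm_support} hold with $c=k^{O(1)}$? For every fixed $k$,
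do read-$k$ formulas have explicit hitting sets of polynomial size?
\end{open*}

\end{document}
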